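\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\bf Remark}
\newtheorem{exm}[thm]{\bf Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\GProj}{GProj}
\DeclareMathOperator{\DProj}{DProj}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\cf}{cf}

\begin{document}
\title[Deconstructing Gorenstein projective modules]
{Deconstructing Gorenstein projective modules needs large cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Under large cardinal hypotheses, the Gorenstein projective modules over any ring are known to form a deconstructible class. We show that this is not a theorem of ZFC. More precisely: (1) there is a commutative coherent ring over which, if $0^\sharp$ does not exist, this class is not deconstructible, is not a Kaplansky class, and is not the left half of a cotorsion pair generated by a set; (2) the same happens for the Ding projective modules over a triangular matrix ring; (3) over a commutative noetherian ring of arbitrary Krull dimension, the Gorenstein projective modules are deconstructible and special precovering in ZFC. The second example comes from adjoining a projective-injective object to a Frobenius category. The method also gives, in ZFC, a flat Gorenstein projective module which is not projective.
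\end{abstract}
\maketitle

\section{Introduction}

Kaplansky proved that a projective module is a direct sum of countably generated ones (\cite{Ka}). For the Gorenstein projective modules of Enochs and Jenda (\cite{EJ}), the expected analogue is that they form a \emph{deconstructible} class: each of them should be a transfinite extension of Gorenstein projective modules taken from a fixed set. By the theorem of Eklof and Trlifaj (\cite{ET}), this would give Gorenstein projective precovers over any ring. Precovers were constructed for commutative noetherian rings with a dualizing complex by J{\o}rgensen (\cite{Jo}), and for those of finite Krull dimension by Murfet and Salarian (\cite{MS}). \v{S}aroch and \v{S}\v{t}ov\'{\i}\v{c}ek solved the parallel approximation problems for Gorenstein injective and Gorenstein flat modules over all rings. They also proved deconstructibility for a subclass of the Gorenstein projective modules, the projectively coresolved Gorenstein flat ones (\cite{SS}).

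For the whole class, the known general results use large cardinals. Cort\'es-Izurdiaga and \v{S}aroch obtain completeness of the Gorenstein projective cotorsion pair from strongly compact cardinals (\cite{CS}). Cox shows that Vop\v{e}nka's principle makes the Gorenstein projective modules, and also the Ding projective modules, deconstructible over every ring (\cite{Co}). These works leave open whether deconstructibility can be proved in ZFC. For recent accounts of the surrounding questions, see \cite{BP,DZ}.

We answer this question in the negative. We construct a Boolean ring $A$ such that the Gorenstein projective modules over $A[x,y]/(x,y)^2$ are not deconstructible unless $0^\sharp$ exists. In particular, deconstructibility fails in G\"odel's constructible universe. We do not decide whether precovers exist over all rings in ZFC. Our result shows that they cannot be obtained there from a generating set.

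A second example, a triangular matrix ring, uses an idea of Chen (\cite{Ch}). He enlarges the class of projective-injective objects of an exact category by keeping only the conflations that are acyclic for suitable test objects. He also shows that the restricted Yoneda functor embeds a Frobenius category into the Gorenstein projective modules over its projective objects. So one may first design a Frobenius category, and afterwards read off the ring. We do this for differential modules and one test module. For both rings, our problem reduces to finding a module $L$ such that $\Ext^j_A(L,F)=0$ for all $j\geq 0$ and all free modules $F$, although its small submodules have nonzero linear forms. We obtain $L$ as an infinite tensor product, in which each factor kills one more extension group.

Two ingredients of the construction are classical. The factors are built from ladder systems, as in the work of Eklof, Shelah, Dugas and G\"obel on almost free modules (\cite{DG,EM}). The use of growing cardinals to raise homological invariants of Boolean rings goes back to Pierce and Osofsky (\cite{Pi,Os}). The new step is to compare tensor products of large ladder modules with tensor products of modules of bounded size.

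We also recall that C.~Zhang announced in 2026 a Gorenstein projective module over a coherent ring which is not Gorenstein flat, at first using a strongly compact cardinal. We have not been able to consult that work, and nothing below depends on it. Our examples show the same phenomenon, and we claim no priority for it.

Here is the plan. Section 2 fixes the notions and gives a criterion for the failure of deconstructibility. In Section 3 we attach a Frobenius category and a ring to a test module; see Theorem \ref{thm:I}. In Section 4 we construct the Boolean ring and prove the basic vanishing result in ZFC; see Theorem \ref{thm:II}. As an application we find a flat Gorenstein projective module that is not projective; the existence of such modules is discussed in \cite{BCE}. Section 5 contains the main result, Theorem \ref{thm:III}. In Section 6 we show that no commutative noetherian ring can serve as an example; see Theorem \ref{thm:IV}. This removes the assumption on the Krull dimension from the existence theorem for precovers in \cite{MS}.

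\section{Preliminaries on Gorenstein projective modules}

This section recalls the notions that we use and proves a criterion in terms of reduced powers. For set-theoretic module theory, our reference is \cite{EM}.

\vskip 5pt

Rings have a unit and modules are left modules. We write $k$ for the field with two elements, so that no signs occur over $k$-algebras. An unadorned $\otimes$ is taken over $k$.

Let $\Lambda$ be a ring. An acyclic complex $T$ of projective modules is \emph{totally acyclic} if $\Hom_\Lambda(T,F)$ is acyclic for every free module $F$. The cycles of such complexes are the \emph{Gorenstein projective} modules. If $\Hom_\Lambda(T,F)$ is acyclic for every flat module $F$, then the cycles are \emph{Ding projective}. We denote the two classes by $\GProj\Lambda\supseteq\DProj\Lambda$. Note that $\Ext^1_\Lambda(G,P)=0$ for $G\in\GProj\Lambda$ and $P$ projective.

The category $\GProj\Lambda$ is Frobenius, and its projective objects are the projective modules. Following \cite[Section 2]{Ch}, an extension-closed full additive subcategory is \emph{admissible} if each of its objects $G$ occurs in conflations $G\to P\to G'$ and $G''\to Q\to G$ of the subcategory with $P,Q$ projective. An admissible subcategory is again Frobenius.

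Let $\mathcal S$ be a set of modules. A module is \emph{$\mathcal S$-filtered} if it is the union of a continuous well-ordered chain of submodules, starting at zero, whose successive factors are isomorphic to members of $\mathcal S$. We form orthogonal classes with respect to $\Ext^1$. Eklof's lemma says that $\mathcal S$-filtered modules belong to ${}^\perp(\mathcal S^\perp)$; see \cite[Lemma 1]{ET}. We consider three properties of a class $\mathcal G$ of modules.
\begin{enumerate}
\item[(D)] $\mathcal G$ is \emph{deconstructible}: there is a set $\mathcal S\subseteq\mathcal G$ such that each module in $\mathcal G$ is $\mathcal S$-filtered.
\item[(G)] $\mathcal G$ is the left half of a cotorsion pair \emph{generated by a set}: we have $\mathcal G={}^\perp(\mathcal S^\perp)$ for a set $\mathcal S$.
\item[(K)] $\mathcal G$ is a \emph{Kaplansky class} (\cite{EL}): there is a cardinal $\kappa$ such that each element of each $G\in\mathcal G$ lies in a submodule $G'$ with $|G'|<\kappa$ and $G',G/G'\in\mathcal G$.
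\end{enumerate}

A filter $\mathcal F$ on a set $I$ is \emph{$\kappa$-complete} if it is closed under intersections of fewer than $\kappa$ members. The \emph{reduced power} $P^I/\mathcal F$ of a module $P$ is the quotient of $P^I$ by the families that vanish on a member of $\mathcal F$.

\begin{lem}\label{lem:crit}
Let $\mathcal G\subseteq\GProj\Lambda$, and let $M$ be a cyclic module. Suppose that for each regular cardinal $\kappa>|\Lambda|+\aleph_0$ there exist
\begin{enumerate}
\item a morphism $f\colon M\to G$ with $G\in\mathcal G$, and
\item a reduced power $K=P^I/\mathcal F$ of a projective module by a $\kappa$-complete filter,
\end{enumerate}
such that $\Ext^1_\Lambda(f,K)\neq0$. Then the image of $f$ lies in no Gorenstein projective submodule of $G$ of cardinality less than $\kappa$. Moreover, $\mathcal G$ has none of the properties {\rm (D)}, {\rm (G)} and {\rm (K)}.
\end{lem}

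\begin{proof}
We claim that $\Ext^1_\Lambda(G',K)=0$ for $G'\in\GProj\Lambda$ with $|G'|<\kappa$. Write $G'=Q/\Omega$ with $Q$ free and $|Q|<\kappa$. Given a morphism $g\colon\Omega\to K$, lift it to a map of sets $\Omega\to P^I$. Linearity of the lift amounts to fewer than $\kappa$ equations, and each of them holds on a member of $\mathcal F$. So $g$ factors through a morphism $\Omega\to P^J$ for some $J\in\mathcal F$. This morphism extends to $Q$, since $\Ext^1_\Lambda(G',P^J)=0$. The claim follows.

Hence $f$ factors through no such $G'$. This gives the first assertion and rules out (K). Given a set $\mathcal S\subseteq\mathcal G$, take $\kappa$ larger than the cardinalities of its members. Then $K\in\mathcal S^\perp$, whereas $\Ext^1_\Lambda(G,K)\neq0$. This rules out (G), and by Eklof's lemma also (D).
\end{proof}

Let $A$ be a $k$-algebra. A \emph{differential module} is an $A$-module $X$ with an endomorphism $d$ such that $d^2=0$. Equivalently, it is a module over $A[\varepsilon]=A\otimes k[\varepsilon]/(\varepsilon^2)$. It is \emph{exact} if $H(X)=\operatorname{Ker}d/\operatorname{Im}d$ vanishes. An exact differential vector space has a \emph{contraction}, that is, a linear map $c$ with $dc+cd=1$. For differential modules $X$ and $M$, the space $\Hom_A(X,M)$ has the differential $f\mapsto df+fd$. An ordinary $A$-module is given the zero differential.

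For an $A$-module $L$, choose a free resolution $\cdots\to P_1\to P_0\to L$. Put $X_L=\bigoplus_{j\geq0}P_j$, with the differential of the resolution and $d(P_0)=0$. For each $A$-module $N$ we have
\begin{equation}\label{eq:H}
H(\Hom_A(X_L,N))\simeq\prod_{j\geq0}\Ext^j_A(L,N).
\end{equation}

\section{Frobenius category from a test module}

In this section we turn orthogonality to a module into Gorenstein projectivity over a suitable ring. We then give a commutative variant of the construction.

\vskip 5pt

Let $A$ be a $k$-algebra and let $E$ be an $A$-module. Denote by $\mathcal A(E)$ the category of differential modules $X$ which are projective over $A$, and for which $\Hom_A(X,E\otimes V)$ is exact for all vector spaces $V$. This condition says that direct sums of copies of $E$ behave as injective objects towards $X$.

In the spirit of \cite[Theorems 4.2 and 5.1]{Ch}, we adjoin $E$ as a new projective object next to $A[\varepsilon]$, keeping only the scalars among the morphisms that start at $E$. The ring of these two objects is
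$$\Gamma=\Gamma(A,E)=\begin{pmatrix}A[\varepsilon]&E\\0&k\end{pmatrix},\qquad\text{where }\varepsilon E=0.$$
A $\Gamma$-module is a triple $(M,V,\gamma)$, formed by a differential module $M$, a vector space $V$ and a morphism $\gamma\colon E\otimes V\to M$ of differential modules. The regular module is $(A[\varepsilon],0,0)\oplus(E,k,{\rm Id})$. The restricted Yoneda functor sends $X$ to $hX=(X,0,0)$.

\vskip 5pt

Our first result describes which of the modules $hX$ are Gorenstein projective. For related descriptions over triangular matrix algebras, see \cite{Zh}.

\begin{thm}\label{thm:I}
Let $X$ be a differential module which is projective over $A$.
\begin{enumerate}
\item There are isomorphisms $\Ext^1_\Gamma(hX,(M,V,\gamma))\simeq H(\Hom_A(X,M))$, which are natural in $X$.
\item The module $hX$ is Gorenstein projective if and only if $X\in\mathcal A(E)$. The functor $h$ identifies $\mathcal A(E)$ with an admissible subcategory of $\GProj\Gamma$.
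\item Let $L$ be an $A$-module with $\Ext_A^j(L,E\otimes V)=0$ for all $j\geq0$ and all $V$. Then $hX_L$ is Ding projective.
\end{enumerate}
\end{thm}

\begin{proof}
The three steps below prove the three statements.

\vskip 3pt
\emph{Step 1.} Consider the projective $A[\varepsilon]$-module $X[\varepsilon]=A[\varepsilon]\otimes_AX$ and its endomorphism
$$\partial(z+\varepsilon z')=dz+\varepsilon(z+dz').$$
Its kernel and its image both equal $\{dz'+\varepsilon z'\mid z'\in X\}$. The map $z+\varepsilon z'\mapsto z+dz'$ identifies its cokernel with the differential module $X$. So $\partial$ defines an acyclic complex $T_X$ of projective $\Gamma$-modules, with all terms equal to $h(X[\varepsilon])$ and all cycles isomorphic to $hX$. It is functorial in $X$.

The complex $\Hom_\Gamma(T_X,(M,V,\gamma))$ has all terms equal to $\Hom_A(X,M)$, and its differential is $f\mapsto df+fd$. This proves (1).

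\vskip 3pt
\emph{Step 2.} If $hX$ is Gorenstein projective, apply (1) to the projective module $(E\otimes V,V,{\rm Id})$ to get $X\in\mathcal A(E)$. Conversely, let $X\in\mathcal A(E)$. The first component of a free $\Gamma$-module is $(A[\varepsilon]\otimes V)\oplus(E\otimes V)$. The first summand has an $A$-linear contraction, so $\Hom_A(X,-)$ sends both summands to exact differential spaces. Thus $T_X$ is totally acyclic.

An extension of differential modules which are projective over $A$ splits over $A$. It follows that $h(\mathcal A(E))$ is extension-closed. The conflations $hX\to h(X[\varepsilon])\to hX$ show that it is admissible.

\vskip 3pt
\emph{Step 3.} A flat $\Gamma$-module $(M,V,\gamma)$ is a direct limit of free ones. Hence $\gamma$ is mono, and its cokernel $\overline M$ is an exact differential module. By \eqref{eq:H}, the space $\Hom_A(X_L,E\otimes V)$ is exact.

A cycle in $\Hom_A(X_L,\overline M)$ is a family $f_j\colon P_j\to\overline M$ with $df_j=f_{j-1}d$, where $f_{-1}=0$. Since $P_j$ is projective and $\overline M$ is exact, we find inductively $g_j\colon P_j\to\overline M$ with $f_j=dg_j+g_{j-1}d$, where $g_{-1}=0$. So $\Hom_A(X_L,\overline M)$ is exact, and then so is $\Hom_A(X_L,M)$. By the first step, $hX_L$ is Ding projective.
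\end{proof}

For $E=A$ there is a commutative substitute for $\Gamma$.

\begin{exm}\label{exm:comm}
Let $A$ be commutative. Put $B=k[x,y]/(x,y)^2$ and $R=A\otimes B$. Let $Y$ be the free $B$-module on $w_0,w_1,\dots$, with the differential
$$d(w_{2n})=xw_n,\qquad d(w_{2n+1})=yw_n.$$
Its kernel and its image both equal $(x,y)Y$, so $Y$ is exact.

Let $L$ be an $A$-module with $\Ext^j_A(L,F)=0$ for all $j\geq0$ and all free $F$. Then $T=X_L\otimes Y$ is a free $R$-module with the differential $\partial=d\otimes1+1\otimes d$. A $k$-linear contraction of $Y$ contracts $T$. Hence $T$ is exact.

Since $B$ is finite dimensional, for each vector space $V$ we have
$$\Hom_R(T,R\otimes V)\simeq\Hom_B\big(Y,\Hom_A(X_L,A\otimes V)\otimes B\big).$$
By \eqref{eq:H}, the space $\Hom_A(X_L,A\otimes V)$ has a contraction, and this contracts the right hand side. Therefore $\cdots\to T\xrightarrow{\partial}T\to\cdots$ is totally acyclic. We obtain a Gorenstein projective $R$-module $G_L=T/\partial T$. \hfill$\square$
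\end{exm}

\section{A Boolean ring and modules of infinite grade}

In this section we construct the Boolean ring $A$, together with test modules whose tensor products have growing grade. We give two applications. Everything here is proved in ZFC.

\vskip 5pt

Recall that all modules over a Boolean ring are flat, and that tensor products of Boolean rings are Boolean. The \emph{grade} $\gr M$ of a module $M$ will mean the least $j\geq0$ such that $\Ext^j(M,F)\neq0$ for some free module $F$ of arbitrary rank. We put $\gr M=\infty$ if there is no such $j$.

\begin{lem}\label{lem:grade}
Let $A$ be a Boolean ring.
\begin{enumerate}
\item If $\gr M\geq d$, then $\gr(M'\otimes_AM)\geq d$ for each module $M'$. For $F$ free we have
$$\Ext^d_A(M'\otimes_AM,F)\simeq\Hom_A(M',\Ext^d_A(M,F)).$$
\item If $L$ is the direct limit of a sequence $M_0\to M_1\to\cdots$ with $\gr M_n\geq n$, then $\gr L=\infty$.
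\end{enumerate}
\end{lem}

\begin{proof}
By flatness we have $\mathbf R\!\Hom_A(M'\otimes_AM,F)\simeq\mathbf R\!\Hom_A(M',\mathbf R\!\Hom_A(M,F))$, which gives (1). For (2), use the exact sequences
$$0\to\bigoplus_{n\geq m}M_n\to\bigoplus_{n\geq m}M_n\to L\to0.$$
They show that $\gr L\geq m$ for each $m$.
\end{proof}

Let $\theta$ be an uncountable regular cardinal. Denote by $D(\theta)$ the ring of those functions $\theta\to k$ which are constant on some final segment. For $i<\theta$, let $\delta_i\in D(\theta)$ be the characteristic function of $\{i\}$. Let $s\colon\theta\to k$ send even ordinals to $0$ and odd ordinals to $1$. Note that $s$ does not belong to $D(\theta)$.

Let $A(\theta)$ be the tensor product of $\theta$ copies of $D(\theta)$, that is, the direct limit of the finite tensor products. For $t<\theta$, write $\delta_{t,i}$ for the element $\delta_i$ of the $t$-th copy.

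An element $a$ of an $A(\theta)$-module $N$ \emph{oscillates} if for each $t<\theta$ there is an element $b\in N$ such that
\begin{equation}\label{eq:osc}
\delta_{t,i}\,b=s(i)\,\delta_{t,i}\,a\qquad\text{for all }i<\theta.
\end{equation}
Thus $b$ plays the role of the product of $a$ with the missing function $s$. A module is \emph{oscillating} if all its elements oscillate.

We have $|A(\theta)|\leq2^\theta$. In an oscillating module, each element lies in an oscillating submodule of cardinality at most $2^\theta$; to find one, adjoin solutions of \eqref{eq:osc} in countably many rounds. Let $C(\theta)$ be the direct sum of a set of representatives of the oscillating modules of cardinality at most $2^\theta$. Then $|C(\theta)|\leq2^{2^\theta}$. Since quotients of oscillating modules are oscillating, we obtain
\begin{equation}\label{eq:test}
\Hom_{A(\theta)}(C(\theta),N)=0\iff N\text{ has no nonzero oscillating submodule}.
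\end{equation}

An additive endofunctor $\Psi$ of the category of vector spaces is \emph{$\theta$-small} if each element of each $\Psi(V)$ comes from $\Psi(V_0)$ for a subspace $V_0\subseteq V$ with $\dim V_0<\theta$. If $V$ is an $A(\theta)$-module, then so is $\Psi(V)$ by functoriality.

\begin{lem}\label{lem:small}
Let $\Psi$ be $\theta$-small and let $V$ be a free $A(\theta)$-module. Then no nonzero element of $\Psi(V)$ oscillates.
\end{lem}

\begin{proof}
Let $a\in\Psi(V)$ oscillate. It comes from a subspace of dimension less than $\theta$, and this subspace involves fewer than $\theta$ copies of $D(\theta)$. Choose $t$ such that the $t$-th copy is not involved, and single out this copy by writing $V=V'\otimes D(\theta)$. Then $a=\Psi(\iota)(a')$ for some $a'\in\Psi(V')$, where $\iota(v)=v\otimes1$.

For $i<\theta$, let $\pi_i\colon V\to V'$ be the evaluation at $i$. We have $\pi_i\iota={\rm Id}$ and $\pi_i\delta_{t,i}=\pi_i$. Take $b$ as in \eqref{eq:osc}. Applying $\Psi(\pi_i)$, we get
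$$\Psi(\pi_i)(b)=s(i)\,a'\qquad\text{for all }i<\theta.$$
The element $b$ comes from a subspace $V_1$ with $\dim V_1<\theta$. For each $v\in V$, the value $\pi_i(v)$ is constant for large $i$. As $\theta$ is regular, the restriction of $\pi_i$ to $V_1$ is independent of $i$ for large $i$. So $s(i)a'$ is constant for large $i$. This forces $a'=0$, and then $a=0$.
\end{proof}

We now fix the ring. Put $\theta_0=\aleph_1$ and $\theta_{n+1}=(2^{2^{\theta_n}})^+$. Set
$$A_n=A(\theta_n),\qquad C_n=C(\theta_n),\qquad A=\bigotimes_{n\geq0}A_n.$$
Then $A$ is a Boolean ring of cardinality $\sup_n\theta_n=\beth_\omega$. For an $A_n$-module $N$, we write $\widetilde N=A\otimes_{A_n}N$. For a finite set $J$ of natural numbers, let $C_J$ be the tensor product over $A$ of the modules $\widetilde C_n$ with $n\in J$. In particular, $C_\emptyset=A$.

\vskip 5pt

Our second result says that each factor raises the grade.

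\begin{thm}\label{thm:II}
We have $\gr C_J\geq|J|$ for each finite set $J$. Moreover, every simple $A$-module has infinite grade.
\end{thm}

\begin{proof}
We use induction on $|J|$; the empty set is clear. Put $n=\max J$, $J'=J\setminus\{n\}$ and $d=|J'|$. By Lemma \ref{lem:grade}(1), it is enough to show that
\begin{equation}\label{eq:goal}
\Hom_{A_n}(C_n,\Ext_A^d(C_{J'},F))=0
\end{equation}
for each free $A$-module $F$.

Let $A'$ be the tensor product of the $A_m$ with $m<n$. Then $C_{J'}=A\otimes_{A'}C'$ for an $A'$-module $C'$, where $|A'|<\theta_n$ and $|C'|<\theta_n$. Consider the functor
$$\Psi(V)=\Ext^d_{A'}(C',A'\otimes V).$$
The module $C'$ has a free resolution whose terms have rank less than $\theta_n$. Each cocycle therefore takes its values in $A'\otimes V_0$ for a subspace $V_0$ of dimension less than $\theta_n$. So $\Psi$ is $\theta_n$-small.

Write $F=A'\otimes V$ with $V$ free over $A_n$. Then $\Ext_A^d(C_{J'},F)\simeq\Psi(V)$ as $A_n$-modules. Now \eqref{eq:goal} follows from Lemma \ref{lem:small} and \eqref{eq:test}.

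Let $S$ be a simple $A$-module. It has dimension one, and we denote its restriction to $A_n$ by $S_n$. For fixed $t$, at most one of the orthogonal idempotents $\delta_{t,i}$ acts nontrivially on $S_n$. So \eqref{eq:osc} is always solvable in $S_n$, and $S_n$ is a direct summand of $C_n$. Hence $\widetilde S_0\otimes_A\cdots\otimes_A\widetilde S_{n-1}$ has grade at least $n$. The direct limit of these quotients of $A$ is $S$, and Lemma \ref{lem:grade}(2) applies.
\end{proof}

We give two applications. The first one shows that even a Ding projective module need not be Gorenstein flat.

\begin{exm}
Let $S$ be a simple $A$-module and let $\Gamma=\Gamma(A,A)$. By Theorems \ref{thm:I} and \ref{thm:II}, the module $G=hX_S$ is Ding projective. Write $(-)^*$ for the $k$-dual, and put $P=(A,k,{\rm Id})$. Then $P^*$ is an injective right $\Gamma$-module, and
$$\Tor_1^\Gamma(P^*,G)^*\simeq\Ext^1_\Gamma(G,P^{**})\simeq\prod_{j\geq0}\Ext_A^j(S,A^{**}).$$
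The submodule $S^*$ of $A^*$ is injective, because $S$ is flat. So it is a direct summand, and $\Hom_A(S,A^{**})\simeq\Hom_A(A^*,S^*)$ is nonzero. Thus $\Tor_1^\Gamma(P^*,G)\neq0$, and $G$ is not Gorenstein flat. \hfill$\square$
\end{exm}

In the second one we adjoin infinitely many projective objects. This yields a flat Gorenstein projective module which is not projective.

\begin{exm}
Let $S=A/\mathfrak m$ be simple. Let $\mathcal C$ be the $k$-linear category with objects $0,1,2,\dots$ and with
$$\mathcal C(0,0)=A,\quad\mathcal C(0,1)=S,\quad\mathcal C(n,n)=\mathcal C(n,n+1)=k\quad(n\geq1).$$
All other morphism spaces are zero. Let $\Lambda$ be obtained by adjoining a unit to the algebra $\Lambda_0=\bigoplus_{m,n}\mathcal C(m,n)$, whose multiplication is opposite to composition. We view contravariant linear functors on $\mathcal C$ as $\Lambda$-modules. Then the functors $H_n=\mathcal C(-,n)$ are projective, and $\Lambda_0=\bigoplus_nH_n$.

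An $A$-module is a functor supported at $0$, and $H_0=A$. In particular, $S$ is a direct limit of free $A$-modules and is therefore flat over $\Lambda$. Splice a free resolution $P_\bullet$ of $S$ over $A$ with the exact sequence $0\to S\to H_1\to H_2\to\cdots$. We get an acyclic complex of projective $\Lambda$-modules
$$T\colon\quad\cdots\to P_1\to P_0\to H_1\to H_2\to\cdots.$$

For a vector space $V$ we have $\Hom_\Lambda(T,\Lambda\otimes V)=\Hom_\Lambda(T,\Lambda_0\otimes V)$. At most two of the $H_n$ are nonzero at any object. So this complex is the direct sum of the complexes $\Hom_\Lambda(T,H_n\otimes V)$. We check that each of them is acyclic.

For $n=0$ we get $\Hom_A(P_\bullet,A\otimes V)$, and Theorem \ref{thm:II} applies. For $n=1$ we get the augmented complex $0\to V\to\Hom_A(P_\bullet,S\otimes V)$. It is acyclic, since $S\otimes_AP_\bullet$ is a resolution of $S\otimes_AS=k$ by flatness. For $n\geq2$ we get $0\to V\xrightarrow{\rm Id}V\to0$.

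Hence $S$ is Gorenstein projective over $\Lambda$. It is not projective, because $\Hom_A(S,P_0)=0$. \hfill$\square$
\end{exm}

\section{Failure of deconstructibility}

In this section we prove the main result. We replace the modules $C_n$, one after the other, by large modules whose small submodules retract onto the ring. The estimate for the grade survives each replacement.

\vskip 5pt

We use the following hypothesis, in which $\square_\mu$ is Jensen's square principle.
\begin{enumerate}
\item[($\star$)] There are arbitrarily large cardinals $\mu$ of cofinality $\omega$ such that $2^\mu=\mu^+$ and $\square_\mu$ holds.
\end{enumerate}
If $0^\sharp$ does not exist, then by Jensen's covering theorem both conditions hold at every singular strong limit cardinal; see \cite[Chapters IV and V]{De}. So ($\star$) holds in that case, and in particular in the constructible universe.

\begin{thm}\label{thm:III}
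Let $A$ be the Boolean ring of Section 4. Put $R=A[x,y]/(x,y)^2$ and $\Gamma=\Gamma(A,A)$. Let $\mathcal G$ be one of the classes $\GProj R$, $\GProj\Gamma$ and $\DProj\Gamma$. Assume {\rm ($\star$)}.
\begin{enumerate}
\item For each cardinal $\kappa$, some module in $\mathcal G$ has an element which lies in no Gorenstein projective submodule of cardinality less than $\kappa$.
\item The class $\mathcal G$ is not deconstructible, is not a Kaplansky class, and is not the left half of a cotorsion pair generated by a set.
\end{enumerate}
\end{thm}

The commutative ring $R$ is coherent, since it is free of finite rank over a Boolean ring. We prepare the proof with three lemmas. The first one is standard, and it is the only place where ($\star$) is used.

A \emph{tail} of a map $\eta$ defined on $\theta$ is the image under $\eta$ of a nonempty final segment.

\begin{lem}\label{lem:ladder}
Assume {\rm ($\star$)}. Let $\theta$ be an uncountable regular cardinal, and let $\kappa,\nu$ be cardinals. Then there are a cardinal $\lambda$ and a family $(\eta_\sigma)_{\sigma\in\Sigma}$ of injective maps $\theta\to\lambda$ with the following properties:
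\begin{enumerate}
\item the members of any subfamily of cardinality less than $\kappa$ have pairwise disjoint tails;
\item for each map $c\colon\lambda\to\nu$, there is $\sigma\in\Sigma$ such that $c\circ\eta_\sigma$ is constant.
\end{enumerate}
\end{lem}

\begin{proof}
Take $\mu>\theta+\kappa+\nu$ as in ($\star$), and put $\lambda=\mu^+$. We quote two results.

First, $\square_\mu$ implies that each stationary subset of $\lambda$ has a stationary subset $\Sigma$ which does not reflect. This means that $\Sigma\cap\beta$ is nonstationary in $\beta$ for all $\beta<\lambda$ of uncountable cofinality; see \cite[Section 2]{CFM}. We take such a set $\Sigma$ consisting of ordinals of cofinality $\theta$.

Second, $2^\mu=\mu^+$ implies the diamond principle on each stationary set of ordinals below $\mu^+$ whose cofinalities differ from $\cf\mu$ (\cite{Sh}). So there are subsets $Z_\sigma\subseteq\sigma$ for $\sigma\in\Sigma$ such that, for each $Z\subseteq\lambda$, we have $Z\cap\sigma=Z_\sigma$ for stationarily many $\sigma$.

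Choose $\eta_\sigma\colon\theta\to\sigma$ strictly increasing and cofinal, with values in $Z_\sigma$ whenever $Z_\sigma$ is unbounded in $\sigma$. A map $c\colon\lambda\to\nu$ has an unbounded fibre $Z$. The limit points of $Z$ form a closed unbounded set. Hence some $\eta_\sigma$ takes its values in $Z$, which proves (2).

For (1) we prove the following by induction on $\beta<\lambda$: for each $\alpha<\beta$, the maps $\eta_\sigma$ with $\sigma\in\Sigma\cap(\alpha,\beta]$ have pairwise disjoint tails inside $(\alpha,\beta)$. This suffices, because subsets of $\lambda$ of cardinality less than $\kappa$ are bounded.

The successor step is clear. Let $\beta$ be a limit ordinal. Since $\Sigma$ does not reflect, there is a continuous increasing sequence $(\beta_\xi)_{\xi<\cf\beta}$, cofinal in $\beta$, with $\beta_0=\alpha$ and with $\beta_\xi\notin\Sigma$ for limit ordinals $\xi$. The intervals $(\beta_\xi,\beta_{\xi+1}]$ cover $\Sigma\cap(\alpha,\beta)$, and we apply the induction hypothesis to each of them.

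If $\beta\in\Sigma$, we add a tail of $\eta_\beta$ above $\alpha$. For $\sigma\in\Sigma\cap\beta$, the image of $\eta_\beta$ has fewer than $\theta$ elements below $\sigma$. These elements are bounded in $\sigma$, so we may shorten the tail of $\eta_\sigma$ to avoid them.
\end{proof}

Let $\kappa$ be an uncountable cardinal. A module over a Boolean ring, with a chosen base point $e$, is called \emph{$\kappa$-split} if each submodule generated by $e$ and fewer than $\kappa$ further elements has a linear form sending $e$ to $1$.

By the tensor product of a family $(M_t,e_t)$ of pointed modules we mean the direct limit of the finite tensor products over the ring, along the maps which insert base points.

If all $M_t$ are $\kappa$-split, then so is their tensor product. Indeed, fewer than $\kappa$ elements come from $\bigotimes_tM_t'$, for submodules $M'_t\ni e_t$ with fewer than $\kappa$ generators. By flatness, $\bigotimes_tM_t'$ is a submodule of $\bigotimes_tM_t$, and on it we take the product of the linear forms. In the same way, extension of scalars between Boolean rings preserves $\kappa$-split modules.

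\begin{lem}\label{lem:large}
Assume {\rm ($\star$)}. Let $\theta,\kappa$ be uncountable regular cardinals, and let $\nu$ be a cardinal. Then there is a $\kappa$-split $A(\theta)$-module $W$ all of whose quotients of cardinality at most $\nu$ are oscillating.
\end{lem}

\begin{proof}
Take $\lambda$ and $(\eta_\sigma)_{\sigma\in\Sigma}$ from Lemma \ref{lem:ladder}, and write $D=D(\theta)$. For $\Sigma'\subseteq\Sigma$, let $Q(\Sigma')$ be the $D$-module with generators $e$, $u_\alpha$ $(\alpha<\lambda)$ and $v_\sigma$ $(\sigma\in\Sigma')$, subject to the relations
\begin{equation}\label{eq:rel}
\delta_i\,v_\sigma=\delta_i\,(u_{\eta_\sigma(i)}+s(i)e)\qquad(\sigma\in\Sigma',\ i<\theta).
\end{equation}
Put $Q=Q(\Sigma)$. The map $Q(\Sigma')\to Q$ is a pushout of a direct sum of copies of the inclusion $\bigoplus_{i<\theta}D\delta_i\to D$. So it is mono.

We claim that $(Q,e)$ is $\kappa$-split. Fewer than $\kappa$ elements lie in some $Q(\Sigma')$ with $|\Sigma'|<\kappa$. By Lemma \ref{lem:ladder}(1), we can choose $c_\alpha\in k$ for $\alpha<\lambda$ such that, for each $\sigma\in\Sigma'$, we have $c_{\eta_\sigma(i)}=s(i)$ for all large $i$. Send $e$ to $1$, send $u_\alpha$ to the constant $c_\alpha$, and send $v_\sigma$ to the function $i\mapsto c_{\eta_\sigma(i)}+s(i)$. The last function vanishes for large $i$, so it lies in $D$. The relations \eqref{eq:rel} are respected, and the claim follows.

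For $t<\theta$, let $Q_t=A(\theta)\otimes_DQ$, formed along the $t$-th copy of $D$. Let $W$ be the tensor product of a family which contains each pointed module $Q_t$ countably infinitely often. Then $W$ is $\kappa$-split.

Let $g\colon W\to N$ be an epimorphism with $|N|\leq\nu$. Take $w\in W$ and $t<\theta$. The element $w$ involves only finitely many factors, so there is a factor $Q_t$ that it does not involve. Using this factor we get a map
$$g'\colon Q\to N,\qquad z\mapsto g(w\otimes z).$$
It is linear over the $t$-th copy of $D$, and $g'(e)=g(w)$.

Apply Lemma \ref{lem:ladder}(2) to the map $\alpha\mapsto g'(u_\alpha)$. We find $\sigma\in\Sigma$ and $c\in N$ with $g'(u_{\eta_\sigma(i)})=c$ for all $i$. By \eqref{eq:rel}, the element $b=g'(v_\sigma)-c$ solves \eqref{eq:osc} for $a=g(w)$. Hence $N$ is oscillating.
\end{proof}

The modules just obtained are far too large for the proof of Theorem \ref{thm:II} to apply to them. In the next lemma we get around this by an induction that carries along all finite products of the remaining modules $C_n$.

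\begin{lem}\label{lem:L}
Assume {\rm ($\star$)}. For each uncountable regular cardinal $\kappa$ there is a $\kappa$-split $A$-module $(L,e)$ with $\gr L=\infty$.
\end{lem}

\begin{proof}
We construct $\kappa$-split $A_n$-modules $W_n$ recursively. Write
$$L_n=\widetilde W_0\otimes_A\cdots\otimes_A\widetilde W_{n-1},\qquad L_0=A.$$
Given $L_n$, put $\rho_n=|A|+|L_n|$. Let $W_n$ be the module of Lemma \ref{lem:large} for $\theta=\theta_n$ and $\nu=2^{\rho_n}$. We claim that
\begin{equation}\label{eq:ind}
\gr(L_n\otimes_AC_J)\geq n+|J|\qquad\text{for all finite }J\subseteq\{n,n+1,\dots\}.
\end{equation}
For $n=0$ this is Theorem \ref{thm:II}.

Assume \eqref{eq:ind} for $n$, and let $J\subseteq\{n+1,n+2,\dots\}$ be finite. Put $M=L_n\otimes_AC_J$ and $d=n+|J|$, so that $\gr M\geq d$. For a vector space $U$, put $N=\Ext^d_A(M,A\otimes U)$. By Lemma \ref{lem:grade}(1), we have to show that $\Hom_{A_n}(W_n,N)=0$.

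The same lemma, together with \eqref{eq:ind} for the set $J\cup\{n\}$, gives
$$\Hom_{A_n}(C_n,N)\simeq\Ext^d_A(L_n\otimes_AC_{J\cup\{n\}},A\otimes U)=0.$$
By \eqref{eq:test}, the module $N$ has no nonzero oscillating $A_n$-submodule.

Let $g\colon W_n\to N$ be a morphism, and let $a$ lie in its image. We have $|M|\leq\rho_n$, so $M$ has a free resolution whose terms have rank at most $\rho_n$. Hence $a$ lies in $N_0=\Ext^d_A(M,A\otimes U_0)$ for a subspace $U_0\subseteq U$ with $\dim U_0\leq\rho_n$. Here $N_0$ is a direct summand of $N$, and $|N_0|\leq\rho_n^{\rho_n}=2^{\rho_n}$.

Compose $g$ with a projection onto $N_0$. The image of the composite contains $a$, and it is oscillating by the choice of $W_n$. So this image is zero, and $a=0$. This proves \eqref{eq:ind}.

Let $L$ be the tensor product of all the $\widetilde W_n$. It is $\kappa$-split. It is also the direct limit of the $L_n$, and $\gr L_n\geq n$. By Lemma \ref{lem:grade}(2) we have $\gr L=\infty$.
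\end{proof}

\vskip 5pt
\noindent{\bf Proof of Theorem \ref{thm:III}:}\quad
We verify the hypothesis of Lemma \ref{lem:crit} in three steps. Note that $|R|=|\Gamma|=|A|$. Fix a regular cardinal $\kappa>|A|$, and take $(L,e)$ from Lemma \ref{lem:L}.

\vskip 3pt
\emph{Step 1.} We assemble the local linear forms on $L$ into a global one. Let $I$ be the set of submodules of $L$ which contain $e$ and have cardinality less than $\kappa$. Let $\mathcal F$ be the filter on $I$ generated by the sets $\{L''\in I\mid L''\supseteq L'\}$ with $L'\in I$. It is proper, and it is $\kappa$-complete since $\kappa$ is regular. Put $K_0=A^I/\mathcal F$.

For each $L'\in I$, choose $r_{L'}\colon L'\to A$ with $r_{L'}(e)=1$. For $z\in L$, the family $(r_{L'}(z))_{L'}$ is defined on a member of $\mathcal F$. We obtain a morphism $L\to K_0$ sending $e$ to $1\neq0$. Let $\varphi$ be the composite
$$X_L\to P_0\to L\to K_0,$$
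where the first map is the projection. Let $e_0\in P_0$ be a lift of $e$. Then
$$\varphi\circ d=0,\qquad d(e_0)=0,\qquad\varphi(e_0)=1.$$

\vskip 3pt
\emph{Step 2.} We treat the ring $\Gamma$. By Theorem \ref{thm:I}(3), the module $hX_L$ is Ding projective. The cycle $e_0$ defines a morphism $f\colon hA\to hX_L$, and $hA$ is cyclic.

Let $K$ be the reduced power of the projective module $(A,k,{\rm Id})$ by $\mathcal F$. Its first component is $K_0$, with zero differential. By Theorem \ref{thm:I}(1), the map $\Ext^1_\Gamma(f,K)$ is identified with the evaluation at $e_0$,
$$H(\Hom_A(X_L,K_0))\longrightarrow H(\Hom_A(A,K_0))=K_0.$$
It sends the class of $\varphi$ to $1$. So Lemma \ref{lem:crit} applies to both $\GProj\Gamma$ and $\DProj\Gamma$.

\vskip 3pt
\emph{Step 3.} We treat the ring $R$, using the Gorenstein projective module $G_L=T/\partial T$ of Example \ref{exm:comm}. The element $\tau=e_0\otimes w_0$ of $T$ satisfies $\partial\tau=x\tau$. So its class defines a morphism $f\colon R/(x)\to G_L$. Put $K=R^I/\mathcal F=K_0\otimes B$.

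Let $\psi\colon Y\to B$ be the $B$-linear map with $\psi(w_0)=y$ and $\psi(w_n)=0$ for $n\geq1$. Then $\psi\circ d=0$. Hence $\chi=\varphi\otimes\psi\colon T\to K$ satisfies $\chi\circ\partial=0$, and it defines a class in $\Ext^1_R(G_L,K)$.

The morphism $f$ lifts to the presentations $R\xrightarrow{x}R$ and $T\xrightarrow{\partial}T$ by sending $1$ to $\tau$ in both degrees. So the pullback of the class of $\chi$ is represented by the element $\chi(\tau)=1\otimes y$, and it vanishes only if this element lies in $xK$. But $xK=K_0\otimes kx$. Therefore $\Ext^1_R(f,K)\neq0$, and Lemma \ref{lem:crit} applies to $\GProj R$. \hfill$\square$

\vskip 5pt

We combine this with the theorem of Cox: under Vop\v{e}nka's principle, $\GProj\Lambda$ and $\DProj\Lambda$ are deconstructible for every ring $\Lambda$ (\cite{Co}).

\begin{cor}
Each of the following statements implies that $0^\sharp$ exists:
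\begin{enumerate}
\item the class $\GProj\Lambda$ is deconstructible for every commutative coherent ring $\Lambda$;
\item the class $\DProj\Lambda$ is deconstructible for every ring $\Lambda$.
\end{enumerate}
If ZFC is consistent, then it proves neither statement. If ZFC with Vop\v{e}nka's principle is consistent, then both statements are independent of ZFC. \hfill$\square$
\end{cor}

\section{The commutative noetherian case}

In this section we show, in ZFC, that the commutative coherent ring in Theorem \ref{thm:III} cannot be replaced by a commutative noetherian one.

\vskip 5pt

A module is \emph{projectively coresolved Gorenstein flat} if it is a cycle of an acyclic complex $T$ of projective modules such that $E\otimes_\Lambda T$ is acyclic for each injective right module $E$. Over any ring these modules are Gorenstein projective. They form a deconstructible class, which is the left half of a complete cotorsion pair; see \cite[Section 4]{SS}.

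The usual comparison with Gorenstein projective modules assumes that flat modules have finite projective dimension, as they do in finite Krull dimension. The following argument uses \v{C}ech complexes instead.

\begin{thm}\label{thm:IV}
Let $\Lambda$ be a commutative noetherian ring of arbitrary Krull dimension. Then every Gorenstein projective $\Lambda$-module is projectively coresolved Gorenstein flat. Consequently, $\GProj\Lambda$ is deconstructible, and every module has a special Gorenstein projective precover.
\end{thm}

\begin{proof}
Let $T$ be totally acyclic. Its terms are projective, so the functors $\Hom_\Lambda(T,-)$ and $-\otimes_\Lambda T$ preserve short exact sequences of complexes. A bounded acyclic complex has a finite filtration with contractible factors. Hence both functors send it to an acyclic complex, and they preserve quasi-isomorphisms between bounded complexes. In particular, $\Hom_\Lambda(T,Z)$ is acyclic for each bounded complex $Z$ of modules of finite projective dimension.

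Each injective module is a direct sum of injective hulls $E(\Lambda/\mathfrak p)$. So it suffices to show that $E(\Lambda/\mathfrak p)\otimes_\Lambda T$ is acyclic for each prime $\mathfrak p$. Choose a maximal ideal $\mathfrak m\supseteq\mathfrak p$. Let $\widehat\Lambda$ be the $\mathfrak m$-adic completion, and let $\omega$ be a bounded normalized dualizing complex of $\widehat\Lambda$.

The \v{C}ech complex on a finite set of generators of $\mathfrak m$ is bounded. Its terms are finite direct sums of localizations $\Lambda_f$, which have projective dimension at most one. By local duality over $\widehat\Lambda$ (\cite[Chapter V]{Ha}), it is isomorphic to $\Hom_{\widehat\Lambda}(\omega,E(\Lambda/\mathfrak m))$ in the bounded derived category of $\Lambda$. It follows that
$$\Hom_\Lambda\big(T,\Hom_{\widehat\Lambda}(\omega,E(\Lambda/\mathfrak m))\big)\simeq\Hom_{\widehat\Lambda}(\omega\otimes_\Lambda T,E(\Lambda/\mathfrak m))$$
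is acyclic. As $E(\Lambda/\mathfrak m)$ is an injective cogenerator over $\widehat\Lambda$, the complex $\omega\otimes_\Lambda T$ is acyclic.

By faithful flatness of $\Lambda_{\mathfrak m}\to\widehat\Lambda$, there is a prime $\mathfrak q$ of $\widehat\Lambda$ lying over $\mathfrak p$. Let $Z$ be the \v{C}ech complex on generators of $\mathfrak q$, localized at $\mathfrak q$. It is a bounded complex of flat $\widehat\Lambda$-modules. So $Z\otimes_{\widehat\Lambda}\omega\otimes_\Lambda T$ is acyclic.

The complex $Z\otimes_{\widehat\Lambda}\omega$ computes the local cohomology of the dualizing complex $\omega_{\mathfrak q}$. Its only nonzero cohomology module is therefore the injective hull $E'$ of $\widehat\Lambda/\mathfrak q$ over $\widehat\Lambda$. Thus $E'\otimes_\Lambda T$ is acyclic.

Finally, $E'$ is injective over $\Lambda$ since $\widehat\Lambda$ is flat, and it contains $\Lambda/\mathfrak p$. So it has $E(\Lambda/\mathfrak p)$ as a direct summand. This proves the first assertion, and the others follow from \cite[Section 4]{SS}.
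\end{proof}

We do not know whether, under ($\star$), every module over the ring $R$ of Theorem \ref{thm:III} has a Gorenstein projective precover.

\end{document}
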